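# Diffusions on a space of random surfaces: construction from conformal samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample $n$ points from the area measure of a Liouville quantum gravity sphere. Forget one of them, together with everything except the conformal positions of the others, and resample what was forgotten. This is a two-dimensional counterpart of Aldous's down-up chain on cladograms. For every $\gamma\in(0,2)$ we prove that, at $n^2$ steps per unit time, the chain converges to a reversible, ergodic diffusion. Along this diffusion the random metric space moves Hölder continuously in the Gromov–Hausdorff–Prokhorov topology and is homeomorphic to the sphere at all times. For $\gamma=\sqrt{8/3}$ we obtain a path-continuous Markov process of unmarked Brownian spheres with spectral gap at least $1/2$. The main step is to show that the conformal positions of $n$ sampled points determine the metric to polynomial accuracy.

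*Keywords:* Brownian sphere, Liouville quantum gravity, Aldous diffusion, down-up chain, stochastic Ricci flow.

## 1. Introduction

We begin with the conformal analogue of a tree shape. Let $\mathbb S=\mathbb C\cup\{\infty\}$ be the Riemann sphere.

**Definition 1.1.** The *cross-ratio* of distinct points $z_1,\dots,z_4\in\mathbb S$ is the image of $z_4$ under the Möbius map sending $z_1,z_2,z_3$ to $0,1,\infty$. The *configuration* $[z_1,z_2,\dots]$ of a finite or infinite sequence of distinct points is the array of cross-ratios of all its quadruples. We write $\mathcal M_n$ for the set of configurations of $n$ points. The *conformal type* $[\mu]$ of a non-atomic probability measure $\mu$ on $\mathbb S$ is the law of the configuration of an infinite i.i.d. sample from $\mu$.

A configuration determines its points, and a conformal type its measure, up to a Möbius map. Like the cladogram spanned by a sample of leaves in a tree, these objects contain no explicit record of distances.

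Forman, Pal, Rizzolo and Winkel [16] constructed diffusions of interval partitions in which masses fluctuate as in population genetics, while a length, read off from the small masses, evolves continuously. From these they built the Aldous diffusion [17], a stationary evolution of the Brownian continuum random tree. Our aim is an evolution of this kind for random surfaces.

Fix $\gamma\in(0,2)$. The *unit-area $\gamma$-quantum sphere* is a random pair $(D,\mu)$, consisting of a metric and a probability measure on $\mathbb S$, considered up to Möbius maps (see Section 2.2). Let $S$ be the isomorphism class of $(\mathbb S,D,\mu)$ in the Gromov–Hausdorff–Prokhorov space $(\mathbb M,d_{\rm GHP})$ of compact metric spaces with a probability measure. For $\gamma=\sqrt{8/3}$, up to a constant factor in the metric, $S$ is the Brownian sphere [20, 28], the scaling limit of uniform planar maps [22, 27].

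**Definition 1.2.** Let $n\ge4$. The *down-up chain* starts from a quantum sphere $(D,\mu)$ with points $y_1,\dots,y_n$ sampled independently from $\mu$. In each step we choose $i\in\{1,\dots,n\}$ uniformly, retain only the configuration $[y_j,\,j\neq i]$, and resample the marked sphere from its conditional law given this configuration. We write $\chi^n_m$ and $S^n_m$ for the values of $[\mu]$ and $S$ after $m$ steps.

Concretely, the down-move removes a puncture. The up-move draws the unit-area Liouville field with $\gamma$-insertions at the remaining punctures and samples a new puncture from its area measure. The configurations alone form a reversible Markov chain on $\mathcal M_n$.

To describe the limit, let $\Pi$ be the law of $[\mu]$. Let $\mathbb X$ be its support in the compact metrizable space of laws of $\mathbb S$-valued arrays. A *polynomial* with *kernel* $f$ is a function $F(\chi)=\int f\,d\chi$, where $f$ is a bounded Borel function of the cross-ratios of the first $k$ points. Writing $\mathbf E_\mu$ for expectation over an i.i.d. sample from $\mu$, we set
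$$F'(\mu,x)=\sum_{i=1}^k\big(\mathbf E_\mu[f\mid y_i=x]-\mathbf E_\mu f\big),\qquad \mathcal E(F)=\mathbf E\int F'(\mu,x)^2\,\mu(dx).\tag{1.1}$$
This energy has the same expression as that of a Fleming–Viot process [32].

**Theorem 1.3** (Scaling limit). *Let $\gamma\in(0,2)$.*

1. *The form $\mathcal E$ is closable in $L^2(\Pi)$. Its closure $(\mathcal E,\mathcal D)$ is the Dirichlet form of a diffusion on $\mathbb X$, whose stationary version $(\chi_t,t\ge0)$ is reversible and ergodic.*
2. *There is a Borel map $\Sigma\colon\mathbb X\to\mathbb M$ with $S=\Sigma([\mu])$ a.s. The process $(\Sigma(\chi_t),t\ge0)$ has a modification $(S_t,t\geq 0)$ whose paths are locally Hölder continuous in $\mathbb M$, with an exponent depending only on $\gamma$.*
3. *In the Skorokhod space of $\mathbb X\times\mathbb M$-valued paths,*
$$\big((\chi^n_{\lfloor n^2t\rfloor},S^n_{\lfloor n^2t\rfloor}),\,t\ge0\big)\ \xrightarrow{\ d\ }\ \big((\chi_t,S_t),\,t\ge0\big).$$

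We complete the proof in Section 5. A limit of spheres may be pinched, so continuity alone does not fix the topology at exceptional times. In Section 6 we rule out such times.

**Theorem 1.4** (Sphericity). *Let $\gamma\in(0,2)$. Almost surely, for every $t\ge0$, the space $S_t$ is homeomorphic to $\mathbb S$ and its measure has full support.*

**Theorem 1.5** (Relaxation). *Let $\gamma\in(\sqrt2,2)$ and $s=2-4/\gamma^2$. Then $s\operatorname{Var}_\Pi(F)\le\mathcal E(F)$ for all $F\in\mathcal D$. The relaxation time of the down-up chain lies between $cn^2$ and $n+n^2/s$ for large $n$, where $c>0$.*

For the Brownian sphere, the conformal structure can be dropped from the state.

**Corollary 1.6.** *For $\gamma=\sqrt{8/3}$, the process $(S_t,t\ge0)$ is a reversible Markov process in $\mathbb M$, stationary with the law of the Brownian sphere. Its paths are locally Hölder continuous and consist of topological spheres. For square-integrable $\phi,\psi$,*
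$$|\operatorname{Cov}(\phi(S_0),\psi(S_t))|\le e^{-t/2}\sqrt{\operatorname{Var}\phi(S_0)\operatorname{Var}\psi(S_0)}.$$

The passage from masses to distances rests on the following static result.

**Theorem 1.7** (Reconstruction). *Let $\gamma\in(0,2)$. There are $\delta>0$, sets $\mathbb Y_n\subset\mathbb M$ with at most $e^n$ elements, and Borel maps $\Sigma_n\colon\mathcal M_n\to\mathbb Y_n$ such that, for every $p$,*
$$\mathbf P\big(d_{\rm GHP}(S,\Sigma_n[y_1,\dots,y_n])>2n^{-\delta}\big)\le C_p\,n^{-p},\qquad n\ge4.$$

Berestycki, Sheffield and Sun [3] showed that the area measure determines the field, and hence, by [20], the metric. Theorem 1.7 is a quantitative version that uses finitely many samples.

### 1.1. Dubédat and Shen's work on the stochastic Ricci flow

The closest earlier work is [11]. Dubédat and Shen perturbed the Ricci flow by a noise that is white for the current metric. On a flat torus they constructed a weak solution for the area measure by means of a Dirichlet form, and they described the modifications needed on other surfaces. Their energy is the squared norm of the $L^2(\mu)$-gradient, and (1.1) is its counterpart for unit area and Möbius-invariant functions. Thus $(\chi_t)$ may be regarded as a normalized stochastic Ricci flow of unmarked spheres, and Theorem 1.3(1) is close in spirit to their construction.

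Their theorem concerns the area measure only. To our knowledge, the results on the evolving metric and its topology, the particle approximation and the spectral gap are new. The dynamical Liouville equation [19] is a different process, whose noise is white for a fixed background metric. Our process involves neither a background metric nor marked points.

### 1.2. Further motivation: Aldous's conjecture, one dimension higher

Aldous [1] studied the chain that removes and reinserts a leaf of a cladogram, and he conjectured that it has a diffusion limit. Its relaxation and mixing times are of order $n^2$ [34, 15]. Löhr, Mytnik and Winter [23] obtained the limit on a space of trees without a metric, and [17] obtained it with the metric. Another diffusion of Brownian trees is constructed in [6].

Our space $\mathbb X$ corresponds to the state space of [23], and $(S_t)$ to the process of [17]. The latter has exceptional times with ternary branch points, whereas our surfaces keep their topology. Many down-up chains can be analysed through an exact commutation relation [14]. We know of none for surfaces, and we use convexity instead.

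Our chain acts on punctured spheres, and we prove nothing about edge flips on planar maps. We also leave open the optimal Hölder exponent, the spectral gap for $\gamma\le\sqrt2$, and the strong Markov property of $(S_t)$ on its own.

### 1.3. Structure of this paper

Section 2 collects what we need about quantum spheres. Section 3 constructs $(\chi_t)$ and proves Theorem 1.5. Theorem 1.7 is proved in Section 4. It is applied in Section 5 to path-continuity, and Section 6 treats sphericity.

### 1.4. Overview of the proof of Theorem 1.3

Given $n$ sampled points, the field is Gaussian, tilted by a negative power of its total mass. *Lemma 2.2* records that this law is log-concave. The Prékopa–Leindler inequality then shows, in *Lemma 4.4*, that any two events that are not too unlikely contain fields that are close in two senses. Their difference has moderate Dirichlet energy, and their area measures are close in Hellinger distance. Deriving concentration from this inequality is an idea of Maurey [25] and Bobkov and Ledoux [4].

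*Proposition 4.3* is deterministic and says that two such fields have almost the same metric. Their difference is small outside an exceptional set, which can be covered by sets of small total quantum diameter. This gives Theorem 1.7.

A macroscopic change of the metric is therefore detected by one of a controlled number of polynomials. *Lemma 5.1* shows that polynomials move slowly along the chain, which gives tightness. *Proposition 3.3* identifies the limit.

## 2. Ingredients for the construction

### 2.1. Technical remarks

*A. Notation.* We give $\mathbb S$ the geodesic distance $|x-y|$ of the unit round sphere, with open balls $B(x,r)$, and put $r_j=2^{-j}$. Constants $C,c>0$ depend only on $\gamma$ and on parameters that are held fixed.

*B. Comparing spaces.* For two metric-measure structures on the same set,
$$d_{\rm GHP}\le\|D-D'\|_\infty+\|\mu-\mu'\|_{\rm TV}.\tag{2.1}$$

### 2.2. Quantum spheres and their samples

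Let $e_1,e_2,\dots$ be a basis of non-constant real spherical harmonics, orthonormal for $\frac1{2\pi}\int\nabla f\cdot\nabla g$. Under $\mathbf P_0$, let $h=\sum_\ell\zeta_\ell e_\ell$ with independent standard Gaussian $\zeta_\ell$. This is the free field on $\mathbb S$, and we denote its covariance by $G$.

Put $Q=2/\gamma+\gamma/2$ and $\hat g(z)=4(1+|z|^2)^{-2}$. Let $M_h$ and $D_h$ be the Liouville quantum gravity measure and metric of $h+\frac Q2\log\hat g$, with $M_h$ scaled to have the surface measure as its mean. Let $d>2$ be the Hausdorff dimension of $D_h$, and set
$$\xi=\gamma/d,\qquad A=M_h(\mathbb S),\qquad \mu=M_h/A,\qquad D=D_h/A^{1/d},\qquad s_n=n-1-4/\gamma^2.$$
For $\mathbf x=(x_1,\dots,x_n)$, let $\mathbf P_{\mathbf x}$ be the law of $h+\gamma\sum_iG(x_i,\cdot)$. We use the following published facts. In (F2) and (F3), $\phi$ is a whole-plane free field and $\phi_r(0)$ is its average on the circle of radius $r$.

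**(F1)** [9, 20, 21]. Almost surely $D_h$ is a length metric inducing the usual topology, and for all continuous $g$ we have $M_{h+g}=e^{\gamma g}M_h$ and $D_{h+g}=e^{\xi g}\cdot D_h$. The latter is the length metric obtained by weighting $D_h$-length by $e^{\xi g}$. The law of $(D_h,M_h)$ is invariant under rotations and reflections.

**(F2)** [10, Proposition 3.1]. Let $K_1,K_2$ be disjoint, connected, compact subsets of a domain $U$, neither a single point. The $D_\phi$-distance from $rK_1$ to $rK_2$ inside $rU$, divided by $r^{\xi Q}e^{\xi\phi_r(0)}$, has moments of all positive and negative orders, bounded in $r$.

**(F3)** [33, Section 2]. The quantum area for $\phi$ of the disc of radius $r$ about $0$, divided by $r^{\gamma Q}e^{\gamma\phi_r(0)}$, has all negative moments, bounded in $r$. Also $A$ has all negative moments. For $1<p<4/\gamma^2$ and $r\le2$,
$$\mathbf E_0\big[M_h(B(x,r))^p\big]\le Cr^{2+(p-1)(2-\gamma^2p/2)}.$$

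**(F4)** [7, Lemma 3.10], [2, Theorem 1.1], [12]. For three distinct points $\mathbf x$, we have $\mathbf E_{\mathbf x}A^q<\infty$ for $q<4/\gamma^2-1$. Under the probability measure proportional to $A^{-s_3}\mathbf P_{\mathbf x}$, the tuple $(D,\mu,x_1,x_2,x_3)$ is a unit-area quantum sphere with three marked points. Up to Möbius maps its law does not depend on $\mathbf x$, and given the unmarked surface the three marks are independent samples from $\mu$. (Coordinate changes hold for all conformal maps simultaneously [35, 8].)

It is convenient to embed the sphere so that the field has no fixed singularities. Fix three caps $O_1,O_2,O_3$ with disjoint closures and let
$$\mathbf P(dh,dx_1,dx_2,dx_3)=Z^{-1}A^{-s_3}\prod_{i=1}^3\mathbf 1_{O_i}(x_i)M_h(dx_i)\ \mathbf P_0(dh).$$
Given these variables, sample $x_4,x_5,\dots$ independently from $\mu$, and put $y_i=x_{i+3}$. By Girsanov's formula for multiplicative chaos, $(h,x_1,\dots,x_n)$ has law
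$$Z^{-1}\prod_{i=1}^3\mathbf 1_{O_i}(x_i)\prod_{i<j}e^{\gamma^2G(x_i,x_j)}\ A^{-s_n}\,\mathbf P_{\mathbf x}(dh)\,d\mathbf x.\tag{2.2}$$
In particular the points have a positive density on $O_1\times O_2\times O_3\times\mathbb S^{n-3}$. Given them, $h$ has the law $\pi_{\mathbf x}$ proportional to $A^{-s_n}\mathbf P_{\mathbf x}$. From (F4) we obtain:

**(F5)** Under $\mathbf P$, the pair $(D,\mu)$ is a unit-area quantum sphere. Considered up to Möbius maps, $(D,\mu,x_1,\dots,x_n)$ is independent of $(x_1,x_2,x_3)$ and has the law of $(D,\mu,y_1,\dots,y_n)$.

**Lemma 2.1.** *The constant $Z$ is finite. The density $W=Z^{-1}A^{-s_3}\prod_iM_h(O_i)$ of the law of $h$ under $\mathbf P$ belongs to $L^{1+\epsilon}(\mathbf P_0)$ for some $\epsilon>0$. Hence a function of $h$ with all moments under $\mathbf P_0$ has all moments under $\mathbf P$.*

*Proof.* For $\mathbf x\in O_1\times O_2\times O_3$, the function $\prod_ie^{\gamma^2G(x_i,\cdot)}$ lies between $c$ and $C\sum_ie^{\gamma^2G(x_i,\cdot)}$. By rotation invariance, the moment bound in (F4) is therefore uniform in such $\mathbf x$. Since $-s_3<4/\gamma^2-1$, formula (2.2) gives $Z<\infty$. It also gives $\mathbf E_0W^{1+\epsilon}=\mathbf EW^\epsilon\le C\,\mathbf EA^{\epsilon(3-s_3)}<\infty$ for small $\epsilon$. The last claim is Hölder's inequality. ∎

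Let $\mathcal T_N=\sigma(\zeta_\ell,\ell>N)$, and write $g_{\mathbf a}=\sum_{\ell\le N}a_\ell e_\ell$ for $\mathbf a\in\mathbb R^N$.

**Lemma 2.2** (Log-concavity). *Suppose $s_n>0$. For almost every $\mathbf x$, the $\sigma$-algebra $\bigcap_N\mathcal T_N$ is trivial under $\pi_{\mathbf x}$. Given $\mathcal T_N$, the vector $(\zeta_1,\dots,\zeta_N)$ has a density $e^{-V}$, where*
$$V(\mathbf a)=\tfrac12|\mathbf a-\mathbf b|^2+s_n\log\int e^{\gamma g_{\mathbf a}}dM+\text{const}\tag{2.3}$$
*for some $\mathbf b\in\mathbb R^N$ and some $\mathcal T_N$-measurable finite measure $M$. Moreover,*
$$\operatorname{Hess}V(\mathbf w,\mathbf w)=|\mathbf w|^2+s_n\gamma^2\operatorname{Var}_\mu(g_{\mathbf w}).$$

*Proof.* Under $\mathbf P_{\mathbf x}$ the $\zeta_\ell$ are independent Gaussians with variance one, and $\pi_{\mathbf x}\ll\mathbf P_{\mathbf x}$. This gives tail triviality. By Lemma 2.1, the scaling identities of (F1) hold $\pi_{\mathbf x}$-a.s. for almost every $\mathbf x$. So $M_h=e^{\gamma g_{\mathbf a}}M$, where $M$ is the chaos of the frozen part of the field. This gives (2.3), and the Hessian follows by differentiation. ∎

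### 2.3. Regular spheres: diameters bounded by masses

Put $\theta=1/(2d)$. Fix $p\in(1,4/\gamma^2)$ and put $\beta=(p-1)(2-\gamma^2p/2)/(2p)>0$.

**Definition 2.3.** Let $D$ be a length metric on $\mathbb S$ inducing the usual topology, let $\mu$ be a probability measure, and let $R\ge1$. The pair is *$R$-regular* if, for all $x$ and $r>0$,
$$\text{(a)}\ \ \operatorname{diam}_DB(x,r)\le R\,\mu(B(x,100r))^\theta,\qquad\text{(b)}\ \ \mu(B(x,r))\le e^Rr^\beta.$$

**Proposition 2.4.** *Under $\mathbf P$, the pair $(D,\mu)$ is $R$-regular for a random variable $R$ with finite moments of all orders.*

*Proof.* By Lemma 2.1 we may work under $\mathbf P_0$. Let $Z_j$ be a maximal $r_j/100$-separated subset of $\mathbb S$, so that $|Z_j|\le C4^j$. Summing the last bound of (F3) over the balls $B(z,2r_j)$, $z\in Z_j$, $j\ge0$, shows that $\sup_{x,r}r^{-\beta}M_h(B(x,r))$ has a finite $p$th moment. As $1/A$ has all moments, $Y=\sup_{x,r}r^{-\beta}\mu(B(x,r))$ has finite mean. Thus $\log^+Y$ has all moments, which proves (b).

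For $r\le1/8$, a *lasso at $(z,r)$* is the union of a loop in $B(z,2r)\setminus B(z,r)$ that winds around $z$ and a path from $B(z,r/4)$ to the complement of $B(z,3r)$. A lasso is connected. Let $\ell(z,r)$ be the infimal $D$-length of such a lasso.

Rotate $z$ to $0$. A lasso can be assembled from crossings of finitely many fixed tubes, scaled by $r$. Near $0$, our field differs from a whole-plane field by a random constant and a bounded function. Since $\xi=\gamma/d$, constants and the normalizing factors of (F2) and (F3) cancel in the ratio $\ell(z,r)/\mu(B(z,r))^{1/d}$. This ratio therefore has all moments, uniformly in $z$ and $r$. A union bound shows that, for each $\epsilon>0$,
$$\Lambda_\epsilon=\sup_{j\ge3}\ \max_{z\in Z_j}\ r_j^\epsilon\,\ell(z,r_j)\,\mu(B(z,r_j))^{-1/d}$$
has all moments.

For $w\in\mathbb S$, choose $z\in Z_i$ within $r_i/100$ of $w$, and a lasso $\mathcal L_i(w)$ at $(z,r_i)$ of length at most $2\ell(z,r_i)$. If $|w-w'|\le r_j/20$, the path of $\mathcal L_j(w)$ crosses the loop of $\mathcal L_{j+1}(w')$. Hence consecutive terms of $\mathcal L_j(w),\mathcal L_{j+1}(w'),\mathcal L_{j+2}(w'),\dots$ intersect, and their loops shrink to $w'$.

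All the balls $B(z,r_i)$ used here lie in $B(w,2r_j)$. For any $q\in(0,\theta]$ they satisfy
$$\mu(B(z,r_i))^{1/d}\le\mu(B(w,2r_j))^\theta\,(Yr_i^\beta)^q.$$
Summing the lengths of the lassos with $\epsilon=\beta q/2$ yields
$$\operatorname{diam}_DB(w,r_j/20)\le C_q\Lambda_{\beta q/2}Y^q\,\mu(B(w,2r_j))^\theta.$$
This proves (a) for $r\le1/160$, with $80$ in place of $100$. A larger ball is connected and is covered by boundedly many balls of radius $1/160$ centred in it, so (a) holds for all $r$ with the constant $C_q\Lambda_{\beta q/2}Y^q$. As $q$ can be arbitrarily small, the best constant in (a) has all moments. ∎

## 3. The diffusion of conformal types

### 3.1. The Dirichlet form

We regard $L^2(\Pi)$ as a subspace of $L^2(\mathbf P)$. For a polynomial $F$ with kernel $f$ on $k$ points, Cauchy–Schwarz and the orthogonality of the centred variables $\mathbf E_\mu[f\mid y_i]$ give
$$\int F'^2\,d\mu\le k\operatorname{Var}_\mu(f).\tag{3.1}$$
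By (F1), $F$ is a smooth function of any finite set of the coordinates $\zeta_\ell$, with
$$\frac{\partial F}{\partial\zeta_\ell}=\gamma\int e_\ell\,F'\,d\mu.\tag{3.2}$$

**Proposition 3.1.** *The form $\mathcal E$ is well-defined and closable. Its closure is a regular, strongly local Dirichlet form on $L^2(\mathbb X,\Pi)$, with $\mathcal E(1)=0$.*

*Proof.* Let $F_j$ be polynomials with $F_j\to0$ in $L^2(\Pi)$, and suppose that $F_j'\to\Phi$ in $L^2(\mathbf P(dh)\mu(dx))$. Fix $\ell$ and condition on all coordinates but $\zeta_\ell$. The conditional density of $\zeta_\ell$ is continuous and positive, by the formula for $W$.

Along a subsequence, for almost every conditioning, $F_j\to0$ and $\partial F_j/\partial\zeta_\ell\to\gamma\int e_\ell\Phi\,d\mu$ in $L^2_{\rm loc}(d\zeta_\ell)$. Differentiation on $\mathbb R$ is closable, so $\int e_\ell\Phi\,d\mu=0$ a.s. Also $\int\Phi\,d\mu=0$. The harmonics and the constants span a dense subspace of $C(\mathbb S)$, so $\Phi=0$. This proves closability, and a constant sequence shows that $\mathcal E(F)$ does not depend on the choice of kernel.

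Polynomials form an algebra on $\mathbb X$, as one sees by evaluating two kernels on disjoint sets of indices, and $F\mapsto F'$ obeys the Leibniz rule. Approximating $\psi\in C^1(\mathbb R)$ by real polynomials gives the chain rule $(\psi(F))'=\psi'(F)F'$. The chain rule yields the Markov property of the form and its strong locality.

Polynomials with continuous kernels separate points, so they are dense in $C(\mathbb X)$. By (3.1), $\|F\|^2+\mathcal E(F)\le(k+1)\mathbf Ef^2$, so they are also dense in $\mathcal D$. Hence the form is regular. ∎

The last bound also shows that $\mathbf E_\mu f\in\mathcal D$ for all square-integrable kernels $f$, and that (3.1) persists for them. By [18, Theorem 7.2.2], there is an associated conservative diffusion on $\mathbb X$. We write $(\chi_t)$ for its stationary version and $(T_t)$ for its semigroup.

### 3.2. Convergence of transition operators

Let $\mathcal G_n=\sigma([y_1,\dots,y_n])$ and $\mathcal G_{n,i}=\sigma([y_j,\,j\le n,\,j\ne i])$. We realize the down-up chain on the whole probability space of Section 2.2, resampling everything given $\mathcal G_{n,i}$. Its transition operator and rescaled energy on $L^2(\mathbf P)$ are
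$$K_n=\frac1n\sum_{i=1}^n\mathbf E[\,\cdot\mid\mathcal G_{n,i}],\qquad\mathcal E_n(u)=n^2\langle u,u-K_nu\rangle=n\sum_{i=1}^n\big\|u-\mathbf E[u\mid\mathcal G_{n,i}]\big\|^2.$$
Note that $K_n$ is self-adjoint and $0\le K_n\le I$.

**Lemma 3.2.** *For $u\in L^2(\mathbf P)$, let $f=\mathbf E[u\mid\mathcal G_n]$ and $F=\mathbf E_\mu f$. Then*
$$\mathcal E(F)\le\mathcal E_n(u),\qquad\|u-f\|^2+\|f-F\|^2\le\mathcal E_n(u)/n.$$

*Proof.* Since $\mathcal G_{n,i}\subset\mathcal G_n$, we have $\mathcal E_n(u)=n^2\|u-f\|^2+\mathcal E_n(f)$. Apply the Efron–Stein inequality given $h$:
$$\|f-F\|^2\le\sum_{i=1}^n\mathbf E\operatorname{Var}\big(f\mid h,(y_j)_{j\ne i}\big)\le\sum_{i=1}^n\mathbf E\operatorname{Var}(f\mid\mathcal G_{n,i})=\mathcal E_n(f)/n.$$
By (3.1), $\mathcal E(F)\le n\|f-F\|^2$. Both claims follow. ∎

**Proposition 3.3.** *If $m_n/n^2\to t>0$, then $K_n^{m_n}u\to T_t\,\mathbf E[u\mid[\mu]]$ in $L^2(\mathbf P)$ for every $u$.*

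*Proof.* Set $\mathcal E=\infty$ on $L^2(\mathbf P)\setminus\mathcal D$. We check that $\mathcal E_n\to\mathcal E$ in the sense of Mosco [30].

Suppose first that $u_n\to u$ weakly, with $\mathcal E_n(u_n)$ bounded. The functions $F_n$ given by Lemma 3.2 also converge weakly to $u$. Closed forms are weakly lower semicontinuous, so $\mathcal E(u)\le\liminf\mathcal E(F_n)\le\liminf\mathcal E_n(u_n)$.

Next let $F$ be a polynomial, with a symmetric kernel $f$ on $k$ points. Let $U_n$ be the average of $f$ over the $k$-subsets of $\{y_1,\dots,y_n\}$, and $U_n^*$ its average over the subsets containing $y_n$. Then $U_n-U_{n-1}=\frac kn(U_n^*-U_{n-1})$. By the law of large numbers, $U_n\to F$ and $k(U_n^*-F)-F'(\mu,y_n)\to0$ in $L^2$. Since $U_{n-1}$ is $\mathcal G_{n,n}$-measurable, symmetry gives
$$\mathcal E_n(U_n)\le n^2\|U_n-U_{n-1}\|^2=k^2\|U_n^*-U_{n-1}\|^2\longrightarrow\mathcal E(F).\tag{3.3}$$
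A diagonal argument gives such an approximating sequence for every $F\in\mathcal D$.

By [30, Theorem 2.4.1], the resolvents $(I+n^2(I-K_n))^{-1}$ converge strongly to the $1$-resolvent of $\mathcal E$ composed with the projection onto $L^2(\Pi)$. Apply the continuous function $x\mapsto e^{-t(1/x-1)}$ on $[0,1]$ to these operators. This gives $e^{-tn^2(I-K_n)}u\to T_t\mathbf E[u\mid[\mu]]$. To conclude, use $\sup_{0\le x\le1}|(1-x)^m-e^{-mx}|\le1/m$. ∎

By stationarity and the Markov property, for bounded Borel $\phi_i$ on $\mathbb X$ and times $t_1<\dots<t_k$,
$$\mathbf E\prod_i\phi_i\big(\chi^n_{\lfloor n^2t_i\rfloor}\big)\longrightarrow\mathbf E\prod_i\phi_i(\chi_{t_i}).\tag{3.4}$$

### 3.3. Ergodicity and proof of Theorem 1.5

**Proposition 3.4.** *Let $n\ge3$ with $s_n>0$, and let $F\in\mathcal D$. Then $s_n\,\mathbf E\operatorname{Var}(F\mid\mathcal G_n)\le\mathcal E(F)$, where $\mathcal G_3$ is trivial.*

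*Proof.* It suffices to treat polynomials. In the setting of Lemma 2.2, (3.2) and $\int F'd\mu=0$ give, for $\mathbf w\in\mathbb R^N$,
$$(\partial_{\mathbf w}F)^2\le\gamma^2\operatorname{Var}_\mu(g_{\mathbf w})\int F'^2d\mu\le s_n^{-1}\operatorname{Hess}V(\mathbf w,\mathbf w)\int F'^2d\mu.$$
The Brascamp–Lieb inequality [5] bounds the variance of $F$ under $e^{-V}$ by the mean of $\sup_{\mathbf w}(\partial_{\mathbf w}F)^2/\operatorname{Hess}V(\mathbf w,\mathbf w)$. Hence $s_n\mathbf E\operatorname{Var}(F\mid\mathbf x,\mathcal T_N)\le\mathcal E(F)$. Let $N\to\infty$, using tail triviality and reverse martingale convergence. By (F5), $\mathbf E\operatorname{Var}(F\mid\mathbf x)=\mathbf E\operatorname{Var}(F\mid\mathcal G_n)$. ∎

*Proof of Theorem 1.3(1).* Only ergodicity remains. Suppose $\mathcal E(F)=0$ and take $n$ with $s_n>0$. By Proposition 3.4 and exchangeability, there is a function $f$ with
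$$F=f[y_1,\dots,y_n]=f[y_{n+1},\dots,y_{2n}]\quad\text{a.s.}$$
The $2n$ points have a positive joint density, so $f$ is almost everywhere constant. ∎

*Proof of Theorem 1.5.* Here $s=s_3>0$, so the first claim is Proposition 3.4 with $n=3$. With the notation of Lemma 3.2,
$$\operatorname{Var}(u)=\|u-f\|^2+\|f-F\|^2+\operatorname{Var}(F)\le(1/n+1/s)\,\mathcal E_n(u).$$
The relaxation time equals $n^2\sup_u\operatorname{Var}(u)/\mathcal E_n(u)$, so the upper bound follows. For the lower bound, take a non-constant polynomial $F$ and $u=U_n$. Then $\operatorname{Var}(U_n)\ge\operatorname{Var}(F)>0$, while $\mathcal E_n(U_n)$ is bounded by (3.3). ∎

## 4. Reconstruction of the metric from a sample

### 4.1. Covering a regular sphere

This subsection and the next are deterministic. Fix an $R$-regular pair $(D,\mu)$ and a mass level $v\in(0,1/2]$, and put
$$L=R+\log(1/v),\qquad\kappa=1+1/\theta.$$
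The *content* $\mathcal C(E)$ of $E\subset\mathbb S$ is the infimum of $\sum_i\operatorname{diam}_DE_i$ over countable covers $(E_i)$ of $E$.

Let $J(x)$ be the least integer $j$ with $\mu(B(x,1000r_j))\le v$. Then $J(x)\ge9$, and $J(x)\le CL$ by (b). Call $x$ *light* if $\mu(B(x,r_{J(x)}))\le v^\kappa$, and *heavy* otherwise.

**Lemma 4.1.**

1. *The sphere is covered by at most $CL/v$ sets of $D$-diameter at most $Rv^\theta$.*
2. *The set of light points has content at most $CLRv^\theta$.*
3. *Every $D$-ball of radius $C'LRv^\theta$ has mass at least $v^\kappa$, for a suitable constant $C'$.*

*Proof.* Given $E\subset\mathbb S$ and $j$, take a maximal $r_j/100$-separated subset of $E\cap\{J=j\}$. The balls of radius $2000r_j$ about its points have bounded overlap, and each has mass greater than $v$. So this subset has at most $C/v$ points.

Thus $E$ is covered by at most $CL/v$ balls $B(x,r_{J(x)}/100)$ with $x\in E$. By (a), each has diameter at most $R\mu(B(x,r_{J(x)}))^\theta$. This is at most $Rv^\theta$ in general, and at most $Rv^{\theta+1}$ if $x$ is light. Claims (1) and (2) follow.

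For (3), let $r$ be twice the bound in (2). A closed $D$-ball of radius $r$ is either the whole sphere or has content at least $r$, because the distance to its centre maps it onto $[0,r]$. In the second case it contains a heavy point $w$. The set $B(w,r_{J(w)})$ has mass greater than $v^\kappa$ and diameter at most $Rv^\theta$. ∎

### 4.2. Stability of the metric

The next lemma adapts the classical comparison between capacity and Hausdorff content.

**Lemma 4.2.** *Let $g$ be smooth and $\epsilon\in(0,1]$. If $\mu(|g|\ge\epsilon/2)\le v^\kappa/2$, then*
$$\mathcal C(|g|\ge\epsilon)\le CRL^6v^\theta\Big(1+\epsilon^{-2}\int|\nabla g|^2\Big).$$

*Proof.* By Lemma 4.1(2), it suffices to cover the heavy points $x$ with $|g(x)|\ge\epsilon$. Fix such a point and write $J=J(x)$. Let $g_j(w)$ be the average of $g$ over $B(w,r_j)$ for the surface measure, and let $I_j(w)=\int_{B(w,r_j)}|\nabla g|^2$.

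By the Poincaré inequality in two dimensions, $|g_{j+1}(w')-g_j(w)|\le CI_j(w)^{1/2}$ whenever $B(w',r_{j+1})\subset B(w,r_j)$. Telescoping gives, for $w\in B(x,r_J)$,
$$|g(w)-g_{J-1}(x)|\le CI_{J-1}(x)^{1/2}+C\sum_{j\ge J}I_j(w)^{1/2}.\tag{4.1}$$

Let $\nu$ be $\mu$ conditioned on $B(x,r_J)\cap\{|g|<\epsilon/2\}$. Since $x$ is heavy, this set has mass at least $v^\kappa/2$. By Fubini's theorem and (b), for $j\ge J$,
$$\int I_j\,d\nu\le I_{J-1}(x)\sup_z\nu(B(z,r_j))\le I_{J-1}(x)\min\{1,\,2v^{-\kappa}e^Rr_j^\beta\}.$$
The square roots of these minima sum to at most $CL$. Integrating (4.1) against $\nu$ therefore gives $|g_{J-1}(x)|\le\epsilon/2+CL\,I_{J-1}(x)^{1/2}$. Now take $w=x$ in (4.1) to obtain
$$\epsilon/2\le CL\sum_{j\ge J-1}I_j(x)^{1/2}.$$
As $\sum j^{-2}<\infty$, there is an index $j=j(x)\ge J-1$ with $I_j(x)\ge c\,\epsilon^2L^{-2}j^{-4}$.

For this index, $500r_j\le1000r_J$. Hence (a) and (b) give
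$$\operatorname{diam}_DB(x,5r_j)\le R\min\{v,\,e^R(500r_j)^\beta\}^\theta\le CRL^4v^\theta j^{-4}.$$
To see the last step, use the first term of the minimum when $j\le C_0L$. For $j>C_0L$, with $C_0$ large, the second term is at most $v\,r_j^{\beta/2}$. Altogether,
$$\operatorname{diam}_DB(x,5r_{j(x)})\le CRL^6v^\theta\epsilon^{-2}I_{j(x)}(x).$$
By Vitali's covering lemma, there is a disjoint subfamily of the balls $B(x,r_{j(x)})$ whose fivefold dilates cover all our points. Summing over this subfamily proves the claim. ∎

Write $H^2(\mu,\mu')=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$ for the squared Hellinger distance, and put $\eta=\theta/(60(\kappa+1))$.

**Proposition 4.3** (Stability). *The following holds for all large $n$. Let $g$ be smooth, and suppose that $(D,\mu)$ and $(D',\mu')=(e^{\xi g}\cdot D,e^{\gamma g}\mu)$ are both $n^\eta$-regular. If*
$$\frac1{8\pi}\int|\nabla g|^2+s_nH^2(\mu,\mu')\le2n^\eta+2,$$
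*then $\|D-D'\|_\infty+\|\mu-\mu'\|_{\rm TV}\le n^{-\eta}$.*

*Proof.* Take $R=n^\eta$, $v=n^{-1/(2\kappa+2)}$ and $\epsilon=n^{-10\eta}$. Then $v^\theta=\epsilon^3$, $v^\kappa\ge n^{-1/2}$ and $L\le Cn^\eta$. Since $H^2=\int(e^{\gamma g/2}-1)^2d\mu$, for large $n$ we have
$$\mu(|g|\ge\epsilon/2)\le C\epsilon^{-2}H^2\le Cn^{21\eta-1}\le v^\kappa/2.$$
Lemma 4.2 now gives $\mathcal C(|g|\ge\epsilon)\le Cn^{-2\eta}$.

Let $P$ be a $D'$-geodesic from $x$ to $y$. The range of the continuous function $t\mapsto D(x,P(t))$ contains $[0,D(x,y)]$. The times at which $|g(P(t))|\ge\epsilon$ have an image of Lebesgue measure at most $\mathcal C(|g|\ge\epsilon)$. The remaining times form countably many intervals, on which $D$-length is at most $e^{\xi\epsilon}$ times $D'$-length. Since $D'\le R$,
$$D(x,y)\le e^{\xi\epsilon}D'(x,y)+Cn^{-2\eta}\le D'(x,y)+C'n^{-2\eta}.$$
The hypotheses are symmetric in the two pairs, so $\|D-D'\|_\infty\le C'n^{-2\eta}$. Finally, $\|\mu-\mu'\|_{\rm TV}\le H\le Cn^{(\eta-1)/2}$. ∎

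### 4.3. Concentration and proof of Theorem 1.7

**Lemma 4.4.** *Let $s_n>0$. For almost every $\mathbf x$, any two Borel sets $\mathcal A,\mathcal B$ of $\pi_{\mathbf x}$-probability at least $e^{-u}$ contain fields whose normalized pairs are of the form $(D,\mu)$ and $(D',\mu')=(e^{\xi g}\cdot D,e^{\gamma g}\mu)$, with $g$ smooth and*
$$\frac1{8\pi}\int|\nabla g|^2+s_nH^2(\mu,\mu')\le2u+2.$$

*Proof.* By tail triviality and reverse martingale convergence, there are $N$ and values of $(\zeta_\ell)_{\ell>N}$ for which both sets have conditional probability at least $e^{-u}/2$. Identify the sets with their sections in $\mathbb R^N$.

For $\mathbf a\in\mathcal A$ and $\mathbf a'\in\mathcal B$, the normalized pairs are related as claimed, with $g$ equal to $g_{\mathbf a'}-g_{\mathbf a}$ plus a constant. From (2.3),
$$\Delta(\mathbf a,\mathbf a'):=V(\mathbf a)+V(\mathbf a')-2V\Big(\frac{\mathbf a+\mathbf a'}2\Big)=\frac{|\mathbf a-\mathbf a'|^2}4-2s_n\log\int\sqrt{d\mu\,d\mu'}.$$
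The first term equals $\frac1{8\pi}\int|\nabla g|^2$. The second is at least $s_nH^2(\mu,\mu')$, because $-\log x\ge1-x$.

Suppose that $\Delta>2u+2$ on $\mathcal A\times\mathcal B$. Then the Prékopa–Leindler inequality applies to $e^{-V}\mathbf 1_{\mathcal A}$, $e^{-V}\mathbf 1_{\mathcal B}$ and the majorant $e^{-V-u-1}$. It gives $e^{-u-1}\ge e^{-u}/2$, which is false. ∎

*Proof of Theorem 1.7.* We may assume that $n$ is large.

*Step 1: a finite net.* Let $\delta\in(0,\eta]$. Apply Lemma 4.1(1) with $R=n^\delta$ and $Rv^\theta=n^{-\delta}/4$. Every $n^\delta$-regular sphere is then within $n^{-\delta}/4$ of a metric-measure space with at most $N=Cn^{\delta+2\delta/\theta}$ points and diameter at most $n^\delta$.

Round its distances up to multiples of $n^{-\delta}/4$, which preserves the triangle inequality, and round its masses to precision $n^{-\delta}/(4N)$. We obtain a set $\mathbb Y_n$ of at most $\exp(CN^2\log n)$ spaces such that every $n^\delta$-regular sphere is within $n^{-\delta}$ of one of them. Fix $\delta$ so small that $|\mathbb Y_n|\le\frac12\exp(n^\eta)$ for large $n$.

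*Step 2: the estimator.* Let $\mathcal R$ be the event that $(D,\mu)$ is $n^\delta$-regular. Let $\hat S(\mathbf x)$ be the first element $\sigma\in\mathbb Y_n$ that maximizes
$$\pi_{\mathbf x}\big(\mathcal R\cap\{d_{\rm GHP}(S,\sigma)\le n^{-\delta}\}\big).$$
If $\pi_{\mathbf x}(\mathcal R)\ge1/2$, this maximum is at least $\exp(-n^\eta)$. In that case the event $\mathcal R\cap\{d_{\rm GHP}(S,\hat S)>2n^{-\delta}\}$ has $\pi_{\mathbf x}$-probability less than $\exp(-n^\eta)$. Otherwise Lemma 4.4, Proposition 4.3 and (2.1) would give spheres from the two events at distance at most $n^{-\eta}\le n^{-\delta}$, contradicting the triangle inequality. Therefore
$$\mathbf P\big(d_{\rm GHP}(S,\hat S(\mathbf x))>2n^{-\delta}\big)\le\exp(-n^\eta)+3\,\mathbf P(\mathcal R^c).$$
By Proposition 2.4, this decays faster than any power of $n$.

*Step 3: removing the embedding.* The tuple $\mathbf x$ is a function of $[\mathbf x]$ and $(x_1,x_2,x_3)$. By (F5), this triple is independent of $(S,[\mathbf x])$. So we can freeze it at a value that does not increase the error probability. This defines $\Sigma_n$, and (F5) allows us to replace $[\mathbf x]$ by $[y_1,\dots,y_n]$. ∎

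By the Borel–Cantelli lemma, $\Sigma_n[y_1,\dots,y_n]\to S$ a.s. Given $h$, the law of this sequence depends only on $[\mu]$. Define $\Sigma(\chi)$ to be the limit of $\Sigma_n$ when this limit exists and is constant $\chi$-a.s., and to be a one-point space otherwise. Then $\Sigma$ is Borel and $S=\Sigma([\mu])$ a.s.

## 5. Path-continuity and the Markov property

### 5.1. Increments of the chain

We use the forward–backward martingale decomposition of Lyons and Zheng [24], in the discrete form of [31].

**Lemma 5.1.** *Let $F$ have a $[0,1]$-valued kernel on $k\le n$ points. Let $1\le m\le n^2$ and $t=m/n^2$. For $\lambda>0$,*
$$\mathbf P\big(|F(\chi^n_m)-F(\chi^n_0)|\ge3\lambda+k\sqrt t\,\big)\le8\exp\Big(-\frac{\lambda^2}{8k^2\sqrt t}\Big).$$

*Proof.* Symmetrize the kernel and let $u_i$ be the value of $U_n$ after $i$ steps. Hoeffding's inequality for U-statistics, applied given $h$, yields $\mathbf P(|u_i-F(\chi_i^n)|\ge\lambda)\le2e^{-\lambda^2n/k}$.

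One step changes $u_i$ by at most $k/n$. Let $w_i$ be the value of $K_nU_n$ after $i$ steps. Then
$$2(u_m-u_0)=\sum_{i=1}^{m-1}(u_{i+1}-w_i)-\sum_{i=1}^{m-1}(u_{i-1}-w_i)+(u_m-u_{m-1})+(u_1-u_0).$$
The first sum consists of martingale differences. By reversibility, the second consists of backward martingale differences. All these differences are bounded by $2k/n$, so Azuma's inequality gives
$$\mathbf P(|u_m-u_0|\ge\lambda+k/n)\le4e^{-\lambda^2/(8k^2t)}.$$
Combine the two bounds, using $1/n\le\sqrt t\le1$. ∎

**Proposition 5.2.** *For every $p$ there is $C$ such that, for all $n\ge4$ and $1\le m\le n^2$, with $t=m/n^2$,*
$$\mathbf P\big(d_{\rm GHP}(S^n_0,S^n_m)>Ct^{\delta/8}\big)\le Ct^p.$$

*Proof.* We may assume that $t$ is small. Put $k=\lfloor t^{-1/8}\rfloor\le n$ and $\epsilon=2k^{-\delta}$. Call a sphere *typical* if, conditionally on it, $\Sigma_k[y_1,\dots,y_k]$ is within $\epsilon$ of $S$ with probability at least $2/3$. By Theorem 1.7 and Markov's inequality, the probability of being atypical decays faster than any power of $t$.

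For $\sigma\in\mathbb Y_k$, let $F_\sigma$ be the polynomial with kernel $\mathbf 1\{d_{\rm GHP}(\Sigma_k,\sigma)\le2\epsilon\}$. Suppose that the spheres at times $0$ and $m$ are typical and more than $4\epsilon$ apart. Some $\sigma\in\mathbb Y_k$ is within $\epsilon$ of $S^n_0$. For this $\sigma$, the triangle inequality gives $F_\sigma(\chi_0^n)\ge2/3$ and $F_\sigma(\chi_m^n)\le1/3$.

Apply Lemma 5.1 with $\lambda=1/12$, noting that $k^2\sqrt t\le k^{-2}$ and $k\sqrt t\le1/12$. A union bound over $\mathbb Y_k$ shows that this event has probability at most $8\exp(k-k^2/1152)$. ∎

### 5.2. Proofs of Theorem 1.3 and Corollary 1.6

*Proof of Theorem 1.3(2) and (3).* Since $S_m^n=\Sigma(\chi_m^n)$ a.s., (3.4) gives convergence of finite-dimensional distributions to those of $(\chi_t,\Sigma(\chi_t))$.

Let $q\ge1$, and let $F$ be a polynomial with a continuous kernel. For $t=m/n^2\le1$, Proposition 5.2 and Lemma 5.1 give
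$$\mathbf E\big[(d_{\rm GHP}(S_0^n,S_m^n)\wedge1)^q\big]\le Ct^{q\delta/8},\qquad\mathbf E|F(\chi_m^n)-F(\chi_0^n)|^q\le Ct^{q/4},$$
uniformly in large $n$. Countably many such polynomials generate the topology of $\mathbb X$.

The chains are stationary, so Kolmogorov's chaining argument on the grid $n^{-2}\mathbb Z$ controls their moduli of continuity. Their one-dimensional marginals do not depend on $n$ or on time. Hence the rescaled chains are tight, with continuous limit points [13, Theorems 3.7.2 and 3.10.2]. This proves (3) and produces the modification $(S_t)$. The first moment bound passes to the limit, so $(S_t)$ is locally Hölder continuous with every exponent less than $\delta/8$. ∎

*Proof of Corollary 1.6.* Let $\iota$ be the involution of $\mathbb X$ that conjugates all cross-ratios. By reflection invariance, $(\iota[\mu],S)$ has the law of $([\mu],S)$. Thus $\iota$ preserves $\Pi$ and $\mathcal E$, it commutes with $T_t$, and $\Sigma\circ\iota=\Sigma$ almost everywhere.

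Conversely, Miller and Sheffield [29, Theorem 1.4] proved that the Brownian sphere, as a metric-measure space, a.s. determines its quantum surface (necessarily up to orientation). So the functions of $\Sigma$ in $L^2(\Pi)$ are exactly the $\iota$-invariant ones. This subspace is preserved by $T_t$, and therefore $(\Sigma(\chi_t))$ is Markov. The covariance bound is Theorem 1.5 with $s=1/2$. The statement on topology is Theorem 1.4, which we prove next. ∎

## 6. Sphericity at all times

Fix $k\ge4$. For an array indexed by $k$ points, let $\operatorname{sep}$ be the least spherical distance from one of its entries to $\{0,1,\infty\}$. For $\rho>0$, let $F_\rho$ be the polynomial with the continuous kernel
$$f_\rho=\min\{1,(2-\operatorname{sep}/\rho)^+\}.$$

**Lemma 6.1.** *For each $T$, almost surely $\sup_{t\le T}F_\rho(\chi_t)\downarrow0$ as $\rho\downarrow0$.*

*Proof.* The sampled points are a.s. distinct, so $\mathbf Ef_\rho^2\to0$. By (3.1), $\|F_\rho\|^2+\mathcal E(F_\rho)\to0$. The maximal inequality for symmetric Markov processes [18, Section 5.1] gives convergence of the supremum to zero in probability. It is monotone in $\rho$, so it converges a.s. ∎

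Call a space *$(w,r)$-pinched* if it has two Borel sets of mass at least $w$, and a set of diameter at most $r$ that meets every path between them. In particular, a space of diameter at most $r$ is $(w,r)$-pinched for all $w\le1$.

**Lemma 6.2.** *Suppose $s_k>0$. For fixed $w,\rho>0$ and all $r\le1$,*
$$\mathbf P\big(S\text{ is }(w,r)\text{-pinched},\ F_\rho([\mu])\le w^4/2\big)\le Cr^{ds_k/2}.$$

*Proof.* Let $E$ be the event that $\operatorname{sep}[x_1,\dots,x_k]\ge\rho$ and that some set $K$ of $D$-diameter at most $r$ meets every path from $\{x_1,x_2\}$ to $\{x_3,x_4\}$. This event is invariant under Möbius maps. For a sphere as in the statement, an i.i.d. sample satisfies $E$ with probability at least $w^4-F_\rho\ge w^4/2$. By (F5), it suffices to bound $\mathbf P(E)$.

Since $x_i\in O_i$ for $i\le3$, compactness gives $\rho'>0$ such that, on $E$, the $k$ points are at spherical distances at least $\rho'$ from each other. A cap of radius $\rho'/2$ then contains at most one of them, and its complement is path-connected. So $K$ lies in no such cap. Hence, on $E$,
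$$Y:=\inf\{D_h(x,y)\colon|x-y|\ge\rho'/2\}\le rA^{1/d}.$$
The variable $Y$ is bounded below by the least crossing distance of finitely many fixed annuli. By (F2) and Lemma 2.1, $1/Y$ has all moments. The Green factors in (2.2) are bounded for separated points, so
$$\mathbf P(\operatorname{sep}\ge\rho,\ A>u)\le Cu^{-s_k}.$$
Take $u=r^{-d/2}$ and add $\mathbf P(Y\le r^{1/2})$ to conclude. ∎

We will use Whyburn's theorem on regular convergence, in the form given by Miermont [26]. Suppose that geodesic spaces homeomorphic to $\mathbb S$ converge in the Gromov–Hausdorff sense to a space that is not a point. Suppose also that for every $\epsilon>0$ there is $r>0$ such that, in all but finitely many of them, each loop of diameter at most $r$ is contractible in its $\epsilon$-neighbourhood. Then the limit is homeomorphic to $\mathbb S$.

*Proof of Theorem 1.4.* Fix an integer $T$ and a Hölder exponent $\alpha$ of $(S_t)$. Let $\mathbb T_j=2^{-j}\mathbb Z\cap[0,T]$. For $t\in[0,T]$, let $t_j\in\mathbb T_j$ be nearest to $t$. Then $d_{\rm GHP}(S_t,S_{t_j})<\eta_j$, where $\eta_j$ is $2^{-j\alpha}$ times a finite random constant. Almost surely all $S_{t_j}$ are geodesic spheres, so every $S_t$ is geodesic.

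*Step 1: full support.* Let $v=2^{-j\alpha/(2\kappa)}$. By Proposition 2.4 and the Borel–Cantelli lemma, for all large $j$, every sphere at a time in $\mathbb T_j$ has a $v^{-\theta/4}$-regular embedding. By Lemma 4.1(3), all its balls of radius $Cv^{\theta/2}$ have mass at least $2^{-j\alpha/2}$. This exceeds $\eta_j$ for large $j$, so every ball of every $S_t$ has positive mass.

*Step 2: no pinching on the grid.* Choose $k$ with $\alpha ds_k/4\ge2$. Apply Lemma 6.2 and the Borel–Cantelli lemma for all rational $w,\rho>0$. Then use Lemma 6.1 to choose $\rho$ with $\sup_{t\le T}F_\rho(\chi_t)\le w^4/2$. We find that a.s., for every $w>0$ and all large $j$, no sphere at a time in $\mathbb T_j$ is $(w,2^{-j\alpha/2})$-pinched. In particular, no $S_t$ is a single point.

*Step 3: no cut points.* Suppose that $S_t\setminus\{z\}$ is the disjoint union of non-empty open sets $V_1,V_2$. Choose $z_i\in V_i$, and let $r$ be the smaller of their distances to $z$. Embed $S_t$ and $S_{t_j}$ in a common space, at Hausdorff and Prokhorov distance less than $\eta_j$. Let $z'\in S_{t_j}$ be within $\eta_j$ of $z$, and let $E_i$ be the set of points of $S_{t_j}$ within $r/2+\eta_j$ of $z_i$. By Step 1, both $E_i$ have mass at least some $w>0$ for all large $j$.

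Every path from $E_1$ to $E_2$ must come within $10\eta_j$ of $z'$. Otherwise, discretize it into steps shorter than $\eta_j$ and move each point by less than $\eta_j$ into $S_t$. This gives a chain from $V_1$ to $V_2$ with steps shorter than $3\eta_j$ that stays at distance more than $8\eta_j$ from $z$. Joining its points by geodesics would connect $V_1$ to $V_2$ without meeting $z$.

Thus $S_{t_j}$ is $(w,20\eta_j)$-pinched for all large $j$. This contradicts Step 2.

*Step 4: regular convergence.* Suppose that, along a subsequence, $S_{t_j}$ contains loops $\ell_j$ with diameters tending to zero that are not contractible in their $\epsilon$-neighbourhoods. The set of points at distance at least $\epsilon$ from $\ell_j$ is then non-empty, and it meets at least two components of the complement of $\ell_j$. Indeed, otherwise it would lie in a compact connected set disjoint from $\ell_j$. The complementary component of that set containing $\ell_j$ would be simply connected and would lie in the $\epsilon$-neighbourhood.

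Choose points $a_j,b_j$ at distance at least $\epsilon$ from $\ell_j$ that are separated by it. Along a further subsequence, $\ell_j$, $a_j$ and $b_j$ converge to points $z$, $a$ and $b$ of $S_t$, with $a,b\ne z$. By Step 3 and local path-connectedness, some path from $a$ to $b$ avoids a ball about $z$. Approximating it by short geodesics in $S_{t_j}$ gives, for large $j$, a path from $a_j$ to $b_j$ that avoids $\ell_j$. This is a contradiction.

Whyburn's theorem therefore applies, and $S_t$ is homeomorphic to $\mathbb S$. All of the above holds on a single event of probability one, for every $t\le T$, and $T$ was arbitrary. ∎
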